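# Saffman–Taylor problem in three dimensions: a resolution by shadows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of Saffman and Taylor. It asks for the shapes that a body of air can keep while it travels through a porous medium filled with a viscous liquid. In the plane, the solutions are found by conformal mapping. In space, the linearized problem is an irregular oblique derivative problem, and its kernel has infinite dimension.

We solve the three-dimensional problem, with no symmetry or smallness assumption. In a tube, every open subset of the cross-section is the shadow of exactly one finger. We also determine the bubbles, in a tube and in the whole space: there is exactly one for each shadow and each admissible speed. The interfaces are real analytic over the shadow.

The same method applies to crystal growth. It shows that the paraboloids of Ivantsov, Horvay and Cahn are the only steady needle crystals that eventually freeze the whole melt.

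## 1. Introduction

When air is pushed into a porous medium saturated with a viscous liquid, it advances in long fingers and in bubbles. A basic question is which shapes can travel without changing.

We write the points of $\mathbb R^3$ as $X=(x,z)$, with $x\in\mathbb R^2$. The medium fills $T=\omega\times\mathbb R$, where $\omega$ is either a bounded smooth connected domain or the whole plane. The air occupies a nonempty open set $A\subset T$ and moves upward with unit speed. If surface tension is neglected, the velocity potential $u$ of the liquid satisfies
$$
\Delta u=0\ \text{ in } T\setminus\overline A,\qquad u=0,\ \ u_\nu=\nu_z\ \text{ on } T\cap\partial A,\qquad u_\nu=0\ \text{ on }\partial T. \tag{1.1}
$$
Here, $\nu$ is the outward unit normal. We extend $u$ by zero to $A$ and use the weak form of (1.1): $u\in H^1_{\rm loc}(\overline T)$,
$$
u=0\ \text{ in } A,\qquad \int_T\nabla u\cdot\nabla\zeta=-\int_A\zeta_z\quad\text{for all }\zeta\in C^1_c(\overline T). \tag{1.2}
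$$
In short, $\Delta u=-\partial_z\chi_A$. We identify sets that differ by a null set, and write $t_\pm=\max\{\pm t,0\}$.

Let $V>0$ be the speed of the liquid far ahead. A solution of (1.2) is called:

- a *finger*, if $\omega$ is bounded, $A$ is bounded above, and $u-Vz_+$ is bounded;
- a *bubble*, if $\overline A$ is a compact subset of $T$, $u-Vz$ is bounded, and $u_z\ge0$.

The last inequality holds for every classical solution, by the maximum principle, since $u_z=\nu_z^2$ on $\partial A$.

In a plane channel the problem is explicitly solvable. Saffman and Taylor [ST] found a finger of every width, and in [TS] they added asymmetric fingers and bubbles. The large literature on selection by surface tension, surveyed in [Ta], starts from those formulas.

Much less is known in space. Axially symmetric fingers in a circular tube have been computed numerically [LT]. We know of no proof that they exist, and of no description of the set of all fingers.

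For bubbles in $\mathbb R^3$, (1.2) says that the $z$-derivative of the Newtonian potential of $A$ equals $Vz+\text{const}$ in $A$. Thus, ellipsoids with a vertical axis are solutions. The same condition describes the bodies that a uniform field magnetizes uniformly in its own direction. In the plane it forces an ellipse (see [KM]). In space, Liu [Li] constructed other solutions, and so disproved the scalar version of Eshelby's strong conjecture. That work gives examples, but no classification.

Our aim is to find all fingers and bubbles. The idea comes from the study of Backus's problem by Kan, Magnanini and Onodera [KMO1], in which $|\nabla U|$ is prescribed on a sphere for a harmonic function $U$. Their linearization at the dipole is an oblique derivative problem whose vector field becomes tangential on the equator. It has a kernel of infinite dimension, which they remove by prescribing data on the equator, as in [JM]. It also loses derivatives, which they avoid by running a fixed-point argument in a symmetric class. That class is axially symmetric in [KMO1]; odd symmetry is also used in [KMO2].

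The same structure is hidden in (1.1). Since $\nabla u=\nu_z\nu$ on $\partial A$, the function $U=2u-z$ satisfies Backus's condition $|\nabla U|=1$ there. For the unit ball, we have that
$$
u=\frac13\Big(z-\frac z{|X|^3}\Big),\qquad \nabla U=2\nu_z\nu-e_z\ \text{ on }\partial A.
$$
This field becomes tangential on the equator, in the same way as the field of the dipole. Hence, one should prescribe data where the interface is vertical. For a free surface, the natural datum is the position of that curve, that is, the *shadow*
$$
G=\{x\in\omega:(x,z)\in A\text{ for some } z\}.
$$
We show that this is the right datum for the nonlinear problem, globally. We set $\lambda=|G|/|\omega|$, with $\lambda=0$ if $\omega=\mathbb R^2$.

**Theorem 1.1** (Fingers). *Let $\omega$ be bounded and let $G\subset\omega$ be nonempty and open. There is a finger with shadow $G$, and it is unique up to vertical translations. It has $V=\lambda$ and*
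$$
A=\{(x,z):x\in G,\ z<h(x)\},
$$
*where $h$ is real analytic in $G$. The interface conditions in (1.1) hold classically on the graph of $h$. Moreover, $h\to-\infty$ at every point of $\omega\cap\partial G$ at which $G$ has an exterior tangent disc.*

**Theorem 1.2** (Bubbles). *Let $G$ be a nonempty bounded open set with $\overline G\subset\omega$. A bubble with shadow $G$ exists if and only if $\lambda<V<1$, and it is then unique up to vertical translations. After a translation,*
$$
A=\{(x,z):x\in G,\ |z|<h(x)\},
$$
*where $h$ is positive, bounded and real analytic in $G$. The interface conditions in (1.1) hold classically on the graphs of $\pm h$. Moreover, $h\to0$ at every point of $\partial G$ at which $G$ has an exterior tangent disc.*

In particular, the solutions with a given speed form a family of infinite dimension.

The shadow also decides a uniqueness question in crystal growth. A *needle crystal* is a nonempty open set $A\subset\mathbb R^3$, bounded above, with a bounded function $u\in H^1_{\rm loc}(\mathbb R^3)$ such that
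$$
u=0\ \text{ in } A,\qquad \Delta u+u_z=-\partial_z\chi_A,\qquad u\to\delta\ \text{ uniformly as } z\to+\infty. \tag{1.3}
$$
These are the traveling waves of the Stefan problem with undercooling $\delta>0$. Ivantsov [Iv] and Horvay and Cahn [HC] found that paraboloids are solutions. Perturbations with fourfold symmetry have been studied by formal expansions [BB, MCS]. We are not aware of an earlier uniqueness theorem.

**Theorem 1.3** (Needle crystals). *If the shadow of a needle crystal is the whole plane, then, after a translation and a rotation about the $z$-axis,*
$$
A=\{2z+\kappa_1x_1^2+\kappa_2x_2^2<0\}\quad\text{for some }\kappa_1,\kappa_2\ge0.
$$

We close with a remark on the proofs. They use no expansion near a known solution. Once $G$ is fixed, a vertical primitive of $u$ solves an obstacle problem over $G$. This is Baiocchi's transformation [Ba], which was applied to Hele-Shaw flows in [EJ]. Bubbles are built by a fixed-point argument in the class of odd functions, and we prove that this symmetry is no restriction. The penalization and the comparison argument are modeled on those for the dam problem [BKS, CC]. Theorem 1.3 follows the scheme, used for the classical obstacle problem in [DF, EFW], of matching a solution with a quadric that has the same behavior at infinity.

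We do not prove smoothness of a bubble across its equator. Nor do we treat surface tension, or bubbles in $\mathbb R^3$ that move obliquely to the far flow.

Section 2 contains the tools common to fingers and bubbles. Theorems 1.1, 1.2 and 1.3 are proved in Sections 3, 4 and 5. Three technical lemmas are left to an appendix.

## 2. Potentials and free boundaries in a tube

All equations and inequalities for $\Delta$ in $T$ are meant weakly, with test functions as in (1.2). Thus, they include the condition on the wall.

By the $L^p$ theory, a solution of (1.2) is in $W^{1,p}_{\rm loc}(\overline T)$ for every finite $p$, so it is continuous. It is harmonic in the open set $\{u\ne0\}$, which does not meet $A$. We shall often use that the Laplacian of a $W^{2,p}$ function vanishes almost everywhere on its zero set.

### 2.1. Maximum principles and potentials

**Lemma 2.1.** *Let $s\in H^1_{\rm loc}(\overline T)$ be continuous.*

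(i) *If $\Delta s\ge0$ in $\{s>0\}$, then $\Delta s_+\ge0$ in $T$. The same holds for $\Delta+\partial_z$.*

(ii) *If $\omega$ and $s$ are bounded and $\Delta s\ge0$, then $s$ is constant.*

(iii) *Suppose that $s\le0$ for $z=0$ and that, for $z>0$, $s_+$ is bounded and $\Delta s\ge0$ where $s>0$. If $\omega=\mathbb R^2$, suppose also that $s_+\to0$ at infinity in that half-space. Then $s\le0$ for $z>0$.*

*Proof.* For (i), we test with $\zeta H(s)$, where $\zeta\ge0$ and $H$ is Lipschitz, nondecreasing and supported in $(0,\infty)$. We then let $H$ tend to $\chi_{(0,\infty)}$.

For (ii), we may assume that $s\ge0$. Caccioppoli's inequality, with a cut-off in $z$ at scale $R$, gives $\int_{|z|<R}|\nabla s|^2\le C/R$.

In (iii), $s_+\chi_{\{z>0\}}$ is subharmonic by (i). It vanishes by (ii) or, if $\omega=\mathbb R^2$, by the usual maximum principle. ∎

For a bounded function $\theta$ with compact support, we define a solution $N[\theta]$ of $\Delta N=\theta$. If $\omega=\mathbb R^2$, it is the Newtonian potential. If $\omega$ is bounded, we expand in Neumann eigenfunctions of $\omega$ and take
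$$
N[\theta](x,z)=\frac1{2|\omega|}\int_T|z-z'|\,\theta(X')\,dX'+N^\perp(x,z).
$$
Here, $N^\perp$ has mean zero on each cross-section and decays exponentially, together with its derivatives. Splitting $\theta$ into slabs of unit height gives $\|N^\perp\|_{C^1}\le C\|\theta\|_\infty$.

In both cases, $N[\theta]\in W^{2,p}_{\rm loc}(\overline T)$ and $\partial_zN[\theta]$ is bounded. The map $N$ commutes with translations and reflections in $z$.

**Lemma 2.2.** *Let $G$ be bounded. If $\theta$ is even in $z$ and $0\le\theta\le\chi_G(x)$, then $|\partial_zN[\theta]|\le\lambda|z|+C_0$, where $C_0$ depends only on $G$ and $\omega$.*

*Proof.* In a tube, the $z$-derivative of the first term of $N[\theta]$ is $|\omega|^{-1}\int_0^z\int_\omega\theta$, which is at most $\lambda|z|$ in modulus. In $\mathbb R^3$, integrating first in $z'$ gives $|\partial_zN[\theta]|\le\int_G(2\pi|x-x'|)^{-1}dx'$. ∎

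### 2.2. The interface over the shadow

**Lemma 2.3** (Nondegeneracy). *Let $P\ge0$ be continuous in a closed ball $\overline B$, with $\Delta P\ge1$ in $B\cap\{P>0\}$. Let $q\ge0$ be a quadratic polynomial with $\Delta q=1$. If $P\le q$ on $\partial B$, then $P\le q$ in $B$.*

*Proof.* The function $P-q$ is subharmonic in $B\cap\{P>0\}$ and nonpositive on the boundary of that set. ∎

We shall use the following classical result. Let $P\ge0$ solve $\Delta P=\chi_{\{P>0\}}$, and let $\{P=0\}$ have positive density at a point of $\partial\{P>0\}$. Near that point, the free boundary is of class $C^1$ and $P$ is $C^2$ up to it [Ca]; both are then analytic [KN]. The argument that verifies the density condition below goes back to Alt [Al] and Caffarelli.

**Proposition 2.4.** *Let $J$ be $\mathbb R$ or $(0,\infty)$, and let $G\subset\omega$ be open. Let $P\in C^1(\omega\times J)$ satisfy $P\ge0$, $u=P_z\ge0$, and*
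$$
\Delta P=\chi_{\{P>0\}}\quad\text{in } G\times J.
$$
*Suppose that $u>0$ for large $z$, that $u$ is harmonic in $(\omega\setminus\overline G)\times J$, and that $P(x,\cdot)$ has a zero in $J$ for every $x\in G$. Let $h(x)$ be its largest zero.*

*Then $h$ is analytic in $G$, and $P$ is analytic up to the graph of $h$. Also, $h\to\inf J$ at every point of $\omega\cap\partial G$ at which $G$ has an exterior tangent disc.*

*Proof.* Over $G$, we have $\{P>0\}=\{z>h\}$. In that set $u$ is harmonic, and so positive.

We fix $X_0=(x_0,h(x_0))$ and a closed ball $\overline B_{2r}(X_0)\subset G\times J$. The part of this ball where $P+|\nabla P|\ge r^2/12$ is a compact subset of $\{P>0\}$. Hence, for some $C>0$ and every horizontal unit vector $e$,
$$
W=Cu-\partial_eP-P\ge-r^2/12\quad\text{in }\overline B_{2r}(X_0).
$$
Suppose that $W(Y)<0$ at some $Y\in B_r(X_0)$. Then $P(Y)>0$. The function $W+|X-Y|^2/6$ is harmonic in $B_r(Y)\cap\{P>0\}$ and nonnegative on the boundary of that set, which is a contradiction.

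Thus, $|\nabla_xP|\le CP_z$ in $B_r(X_0)$, and $h$ is Lipschitz near $x_0$. The result quoted above then gives analyticity.

Next, let $x_1\in\omega\cap\partial G$ have an exterior tangent disc $D\subset\omega$, and let $e$ point from $x_1$ to its center. Suppose that $h(x_j)\ge z_1\in J$ for some $x_j\to x_1$. Then $P(x_1,z_1)=0$, and so $\nabla P(x_1,z_1)=0$.

On the other hand, $u$ is positive and harmonic in $D\times J$. Hopf's barrier gives $u(x_1+te,z)\ge ct$ for small $t>0$, uniformly for $z$ in an interval $[z_1-\varepsilon,z_1]\subset J$. Hence $P(x_1+te,z_1)\ge c\varepsilon t$, a contradiction. ∎

## 3. Fingers

In this section $\omega$ is bounded. We show that the fingers with shadow $G$ correspond to the solutions of
$$
w\ge0,\qquad \Delta w=\chi_G(x)\,\chi_{\{w>0\}}\ \text{ in } T,\qquad w-\tfrac\lambda2z_+^2\ \text{ is bounded}. \tag{3.1}
$$
We let $\psi$ solve $\Delta_x\psi=\chi_G-\lambda$ in $\omega$, with zero Neumann data.

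### 3.1. The obstacle problem

**Proposition 3.1.** *Problem (3.1) has exactly one solution. It satisfies $w_z\ge0$ and tends uniformly to $0$ as $z\to-\infty$.*

*Proof.* We set
$$
\underline w=\big(\tfrac\lambda2z_+^2+\psi-\max\psi\big)_+,\qquad \overline w=\tfrac\lambda2z_+^2+\psi-\min\psi.
$$
Then $0\le\underline w\le\overline w$ and $\Delta\overline w\le\chi_G$. Also, $\Delta\underline w=\chi_G$ where $\underline w>0$.

Let $w_R$ minimize $\int(\frac12|\nabla w|^2+\chi_Gw)$ among the nonnegative functions on $\omega\times(-R,R)$ that equal $\underline w$ for $z=\pm R$. It solves the equation in (3.1); see [Fr, Chapter 1]. The functions $w_R-\overline w$ and $\underline w-w_R$ are subharmonic where they are positive, so that $\underline w\le w_R\le\overline w$. By the $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}(\overline T)$ to a solution of (3.1).

Now, let $w$ be any solution. If $w_1,w_2\ge0$ solve the equation in (3.1), then $(w_1-w_2)_+$ is subharmonic, by Lemma 2.1(i). For $t>0$, the function $(w(x,z)-w(x,z+t))_+$ is also bounded, and it vanishes for large $z$. By Lemma 2.1(ii) it is zero. Thus, $w_z\ge0$.

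As $z\to-\infty$, $w$ converges uniformly to a function $w_0(x)\ge0$. This is subharmonic, and hence constant. It also satisfies $\Delta w_0=\chi_G$ where $w_0>0$, so that $w_0=0$.

Finally, for two solutions of (3.1), $|w_1-w_2|$ is bounded and subharmonic, and it tends to $0$ as $z\to-\infty$. Therefore, it vanishes. ∎

**Lemma 3.2.** *Let $(A,u)$ be a finger with shadow $G$. Then $V=\lambda$ and, after a vertical translation, $w(x,z)=\int_{-\infty}^zu(x,t)\,dt$ solves (3.1). Moreover, $\chi_A=\chi_G-\Delta w$.*

*Proof.* The function $u_-$ is bounded and subharmonic, and it vanishes for large $z$. Hence $u\ge0$, and then $\Delta u\ge0$ by Lemma 2.1(i).

This means that $\partial_z\chi_A\le0$. Consequently, $u$ vanishes below every point of $A$, and $\chi_A(\cdot,z)\to\chi_G$ as $z\to-\infty$.

In particular, $u=0$ in $D\times(-\infty,z_1)$ for some disc $D$ and some $z_1$. We set $E(z)=\int_\omega u^2dx$. From $\Delta u^2\ge2|\nabla u|^2$ and Poincaré's inequality, we obtain $E''\ge c^2E$ for $z<z_1$, with $c>0$. Since $E$ is bounded there, it decays exponentially as $z\to-\infty$. So does $u$, uniformly and in $H^1$ on unit slabs, because it is subharmonic.

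Thus, $w$ is well defined, and $\Delta w+\chi_A$ does not depend on $z$. Letting $z\to-\infty$ gives
$$
\Delta w=\chi_G-\chi_A.
$$
Since $w=0$ in $A$, the equation in (3.1) follows.

For large $z$, the function $w-\frac\lambda2z^2-\psi$ is harmonic and has polynomial growth. By separation of variables, it equals $c_1z+c_0+o(1)$, and its $z$-derivative tends to $c_1$. Hence $V=\lambda$, and a translation removes $c_1$. ∎

### 3.2. Proof of Theorem 1.1

Uniqueness follows from Lemma 3.2 and Proposition 3.1.

For existence, let $w$ solve (3.1) and set $u=w_z$. The function $w-\frac\lambda2z_+^2$ is bounded and has bounded Laplacian, so $u-\lambda z_+$ is bounded.

If $x_0\in G$, we take a ball of fixed small radius centered at $X_0=(x_0,z_0)$ and apply Lemma 2.3 with $q=|X-X_0|^2/6$. Since $w\to0$ as $z\to-\infty$, we get $w(X_0)=0$ for $z_0$ sufficiently negative.

Thus, Proposition 2.4 applies with $P=w$ and $J=\mathbb R$. With $A=\{x\in G,\ z<h(x)\}$, we have $\Delta w=\chi_G-\chi_A$, and differentiating in $z$ gives (1.2). Since $u$ is smooth up to the graph of $h$, the interface conditions hold there classically. ∎

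**Remark 3.3.** By uniqueness, a finger has all the symmetries of the pair $(\omega,G)$. Concentric discs give an axially symmetric finger in a circular tube for every $V\in(0,1)$.

## 4. Bubbles

For a bubble, there is no end of the tube from which to integrate, and (3.1) is not available. We replace that end by a plane of symmetry.

### 4.1. Symmetry and admissible speeds

**Lemma 4.1.** *Every bubble has $\lambda<V<1$. After a vertical translation, $u=Vz-\partial_zN[\chi_A]$ is odd in $z$, and $A=\{x\in G,\ |z|<h(x)\}$ with $h>0$ almost everywhere in $G$.*

*Proof.* Let $N=N[\chi_A]$. The function $u-Vz+N_z$ is bounded and harmonic, and hence constant. A translation makes it zero.

For $x\in G$, we choose $z_0$ with $(x,z_0)\in A$ and set $P(x,z)=\int_{z_0}^zu(x,t)\,dt$. Since $u_z\ge0$, we have $P\ge0$, and $P=0$ in $A$. Moreover, $P+N-Vz^2/2$ does not depend on $z$.

Let a tilde denote reflection in $z$. Then $N-\tilde N=\tilde P-P$ over $G$, and an integration by parts gives
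$$
\int_T|\nabla(N-\tilde N)|^2=-\int_T(\chi_A-\chi_{\tilde A})(\tilde P-P)=-\int_A\tilde P-\int_{\tilde A}P\le0.
$$
In a tube there is no contribution from infinity, because $N$ and $\tilde N$ have the same slopes at each end. Hence $A=\tilde A$, and $u$ is odd.

For $z>0$, it follows that $u\ge0$, so that $\partial_z\chi_A=-\Delta u\le0$. This gives the form of $A$.

Next, we test $\Delta N_z=\partial_z\chi_A$ with $N_z$. Since $\nabla N_z=Ve_z$ in $A$, we obtain
$$
V|A|=\int_T|\nabla N_z|^2\ge V^2|A|.
$$
Equality would give $\nabla N_z=V\chi_Ae_z$, and then $\chi_A$ would depend on $z$ only. Thus, $V<1$.

Finally, in a tube we have $\int_\omega(u_z+\chi_A)\,dx=V|\omega|$ for almost every $z$. Hence $z^{-1}\int_\omega u\,dx\to(V-\lambda)|\omega|$ as $z\to0^+$. This limit is positive, by Hopf's lemma on the plane $z=0$ outside $\overline G$. ∎

### 4.2. Uniqueness

**Proposition 4.2.** *Two bubbles with the same $G$ and $V$, normalized as in Lemma 4.1, coincide.*

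*Proof.* We work in $z>0$. There, $\Delta u_i=\mu_i$, where $\mu_i$ is the image of the measure $\chi_G\,dx$ under $x\mapsto(x,h_i(x))$. Let $v=u_1-u_2$ and $F=\{h_1(x)<z<h_2(x)\}$.

For almost every $x\in G$, $v$ vanishes at the lower of the two points $(x,h_1(x))$ and $(x,h_2(x))$. We use the second inequality of Lemma A.1 on the graph of $h_1$ over $\{h_1<h_2\}$, and the first inequality elsewhere. This gives
$$
\Delta v_+\ge(\mu_1-\mu_2)\big|_{\{h_1(x)<h_2(x)\}}=\partial_z\chi_F. \tag{4.1}
$$

We set
$$
I(z)=\int_\omega v_+\,dx,\qquad K(z)=|\{x:(x,z)\in F\}|.
$$
The function $I$ is continuous and bounded, with $I(0)=0$. If $\omega=\mathbb R^2$, this follows from $v=O((1+z)|X|^{-3})$ at infinity.

By (4.1), $I'-K$ is nondecreasing. For large $z$, $K=0$ and $I$ is convex and bounded, so that $I'\le0$. Therefore, $I'\le K$ on $(0,\infty)$. Since $h_1>0$ almost everywhere in $G$, we have $K(z)\to0$ as $z\to0^+$. Hence $I(z)=o(z)$.

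Exchanging $u_1$ and $u_2$, we conclude that $\int_\omega|v|\,dx=o(z)$. Thus, $v=v_z=0$ on $(\omega\setminus\overline G)\times\{0\}$.

The set $\{u_1>0\}\cap\{u_2>0\}$ is connected, because both functions are nondecreasing in $z$. By unique continuation, $v=0$ in it. By continuity and monotonicity, both functions vanish below it. Hence $u_1=u_2$, and then $A_1=A_2$. ∎

### 4.3. Proof of Theorem 1.2

It remains to construct a bubble when $\lambda<V<1$. For $\theta$ as in Lemma 2.2, we set
$$
u[\theta]=Vz-\partial_zN[\theta].
$$
This function is odd in $z$, and $u[\theta]\ge(V-\lambda)z-C_0$ for $z>0$. We fix $L$ with $(V-\lambda)L-C_0\ge1$.

*Step 1: a fixed point.* For $0<\varepsilon<1$, let $\beta_\varepsilon(t)=\min\{1,(1-t/\varepsilon)_+\}$. The map
$$
\theta\mapsto\chi_G(x)\,\beta_\varepsilon\big(u[\theta](x,|z|)\big)
$$
sends the set of even functions with $0\le\theta\le\chi_{G\times(-L,L)}$ into itself. It is continuous and compact in $L^2$. By Schauder's theorem, it has a fixed point $\theta_\varepsilon$.

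Let $u_\varepsilon=u[\theta_\varepsilon]$. Since $\partial_z\theta_\varepsilon\in L^p$ for every finite $p$, we have $u_\varepsilon\in W^{2,p}_{\rm loc}(\overline T)$. For $z>0$, $u_\varepsilon$ is harmonic where it is negative, so $u_\varepsilon\ge0$ by Lemma 2.1(iii).

We integrate $\Delta u_\varepsilon=-\partial_z\theta_\varepsilon$ from $0$ to $z$. For $P_\varepsilon=\int_0^zu_\varepsilon\,dt$, this gives
$$
\Delta P_\varepsilon=f_\varepsilon(x)-\theta_\varepsilon,\qquad f_\varepsilon=\partial_zu_\varepsilon(x,0)+\chi_G\ge\chi_G.
$$

*Step 2: the limit.* Along a subsequence, $\theta_\varepsilon\rightharpoonup\theta$, and $u_\varepsilon\to u=u[\theta]$ locally uniformly. For $z>0$, we have $u\ge0$. Also, $\theta u=0$, because $\theta_\varepsilon u_\varepsilon\le\varepsilon$. With $P=\int_0^zu\,dt$, we obtain
$$
\Delta P=f(x)-\theta\quad\text{for } z>0, \tag{4.2}
$$
where $f\ge\chi_G$ is a distribution on $\omega$.

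Since $u$ is harmonic where it is positive, it is subharmonic for $z>0$. This has two consequences. First, $u\le Vz$ by Lemma 2.1(iii), so that $P\le Vz^2/2$. Second, $\partial_z\theta\le0$. Thus, almost everywhere, $\theta(x,z)>0$ implies that $u(x,\cdot)=0$ on $(0,z)$. In other words,
$$
\theta=0\quad\text{a.e. in }\{P>0\}. \tag{4.3}
$$

We test (4.2) with a nonnegative $\zeta\in C_c^\infty(\omega)$ and average over $0<z<t$. This gives $\langle f,\zeta\rangle\le(1+V)\int\zeta+O(t^2)$. Hence $f$ is bounded, and $P\in W^{2,p}_{\rm loc}(\omega\times(0,\infty))$.

*Step 3: the shadow is exactly $G$.* We extend $P$ by zero for $z<0$. By (4.2) and (4.3), $\Delta P\ge1$ in $\{P>0\}$ over $G$. We fix $V'\in(V,1)$ and apply Lemma 2.3 in a ball $B_r(x_0,z_0)$ whose closure lies in $G\times\mathbb R$, with
$$
q=\frac{V'}2(z-z_0)^2+\frac{1-V'}4|x-x_0|^2.
$$
If $z_0\le cr$, with $c=c(V,V')>0$ small and $z_0\ge0$, then $q\ge Vz_+^2/2\ge P$ on the boundary of the ball. Hence $P(x_0,z_0)=0$.

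Thus, $P$ vanishes in a neighborhood of $G\times\{0\}$. There, (4.2) gives $f=\theta\le1$, so that $f=1$ in $G$. It follows that $\theta=1$ almost everywhere in $\{P=0\}\cap(G\times(0,\infty))$. Together with (4.3), this yields
$$
\Delta P=\chi_{\{P>0\}}\quad\text{in } G\times(0,\infty).
$$

*Step 4: conclusion.* Proposition 2.4 applies with $J=(0,\infty)$. It gives an analytic function $h$ with $0<h\le L$ and the stated boundary behavior. By Step 3, $\theta=\chi_A$ for $A=\{x\in G,\ |z|<h(x)\}$. So $(A,u)$ solves (1.2), and $u-Vz$ is bounded.

It remains to check that $u_z\ge0$. For $t>0$, let $s=u(x,z)-u(x,z+t)$. If $z>0$ and $s>0$, then $P>0$ at both $(x,z)$ and $(x,z+t)$, so $s$ is harmonic there by (4.3). Moreover, $s\le0$ for $z=0$, and $s\to-Vt$ at infinity. Lemma 2.1(iii) gives $s\le0$.

Thus, $(A,u)$ is a bubble with shadow $G$. Lemma 4.1 and Proposition 4.2 complete the proof. ∎

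**Remark 4.3.** For $\omega=\mathbb R^2$, the theorem describes every smooth connected body that a uniform field magnetizes uniformly in its own direction. Up to translations, such a body is determined by its shadow and by its demagnetizing factor $V$.

## 5. Needle crystals

In this section, we write $\mathcal L=\Delta+\partial_z$.

### 5.1. The paraboloids

We first put the solutions of [Iv, HC] in the form we need. For $\kappa_1,\kappa_2\ge0$ and $s\ge0$, let
$$
F(X,s)=2z-s+\sum_{i=1}^2\frac{\kappa_ix_i^2}{1+\kappa_is},\qquad m(s)=\frac{e^{-s/2}}{4\sqrt{(1+\kappa_1s)(1+\kappa_2s)}}.
$$
We define
$$
w_\kappa=\int_0^\infty F_+\,m\,ds,\qquad p_\kappa=\int_0^\infty F\,m\,ds.
$$

**Lemma 5.1.** *The function $w_\kappa$ vanishes exactly on $\{2z+\kappa_1x_1^2+\kappa_2x_2^2\le0\}$ and solves $\mathcal Lw_\kappa=\chi_{\{w_\kappa>0\}}$. The difference $w_\kappa-p_\kappa$ is $O(1+|z|)$ and tends uniformly to $0$ as $z\to+\infty$. Moreover, for some constant $c$,*
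$$
p_\kappa=\big(1-q_1(\kappa)-q_2(\kappa)\big)z+\frac12\sum_{i=1}^2q_i(\kappa)x_i^2+c,\qquad q_i(\kappa)=2\int_0^\infty\frac{\kappa_i\,m(s)}{1+\kappa_is}\,ds.
$$

*Proof.* The function $F$ is decreasing in $s$. Where $F(X,0)>0$, it has a single zero $\sigma(X)$. A direct computation gives
$$
|\nabla F|^2=-4F_s,\qquad (\mathcal LF)\,m=-4m'.
$$
The first identity implies $\nabla F\cdot\nabla\sigma=4$ at $s=\sigma$. Hence, where $w_\kappa>0$,
$$
\mathcal Lw_\kappa=\int_0^\sigma(\mathcal LF)\,m\,ds+4m(\sigma)=4m(0)=1.
$$
Both $w_\kappa$ and $\nabla w_\kappa$ vanish on the paraboloid, so the equation holds in $\mathbb R^3$.

The bounds on $w_\kappa-p_\kappa$ follow from $0\le F_-\le(s-2z)_+$. The coefficient of $z$ in $p_\kappa$ is obtained from $\mathcal Lp_\kappa=1$. ∎

### 5.2. Proof of Theorem 1.3

We may assume that $A\subset\{z<0\}$. By Lemma 2.1(i) and Lemma A.2, we have $u_-=0$, and then $\mathcal Lu\ge0$. Hence $\partial_z\chi_A\le0$, and $u$ vanishes below every point of $A$.

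The shadow is the whole plane, so $w=\int_{-\infty}^zu\,dt$ is well defined. The distribution $\mathcal Lw+\chi_A$ does not depend on $z$, and it equals $1$ in $A$. Therefore,
$$
w\ge0,\qquad \mathcal Lw=1-\chi_A=\chi_{\{w>0\}}.
$$

The fundamental solution of $-\mathcal L$ is
$$
\Gamma(X)=\frac{e^{-(|X|+z)/2}}{4\pi|X|},\qquad\text{and}\qquad\int_{\mathbb R^2}\Gamma\,dx=\min\{1,e^{-z}\}.
$$
Hence, $W=\Gamma*\chi_A$ satisfies $0\le W\le e^{-z}$ for $z\ge0$, and $0\le W\le1+|z|$ for $z\le0$. By interior estimates, $W_z$ is also $O(1+|z|)$ and tends uniformly to $0$ as $z\to+\infty$.

The function $p=w-W$ solves $\mathcal Lp=1$. Lemma A.2, applied to $|p_z-\delta|$, gives $p_z=\delta$. Thus,
$$
p=\delta z+\varphi(x),\qquad \Delta_x\varphi=1-\delta,\qquad \varphi=w(x,0)-W(x,0)\ge-1.
$$

By Liouville's theorem, $\varphi$ is a polynomial of degree at most two. Since it is bounded below, a horizontal rigid motion puts it in the form
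$$
\varphi=\text{const}+\tfrac12(q_1x_1^2+q_2x_2^2),\qquad q_1,q_2\ge0,\qquad q_1+q_2=1-\delta<1.
$$
By Lemma A.3, there is $\kappa$ with $q_i(\kappa)=q_i$. Since $\delta>0$, a vertical translation then gives $p=p_\kappa$.

Now, $\mathcal L|w-w_\kappa|\ge0$ by Lemma 2.1(i), and $w-w_\kappa=W-(w_\kappa-p_\kappa)$. Lemma A.2 gives $w=w_\kappa$. Since $\chi_A=1-\mathcal Lw$, the proof is complete. ∎

## Appendix A. Technical lemmas

The first lemma is a form of Kato's inequality; see [BP].

**Lemma A.1.** *Let $v\in H^1_{\rm loc}$ be continuous and let $\mu$ be a signed Radon measure. Suppose that $\int\nabla v\cdot\nabla\zeta=-\int\zeta\,d\mu$ for all continuous $\zeta\in H^1$ with compact support. Then $\Delta v_+$ is a measure, and*
$$
\Delta v_+\ge\chi_{\{v>0\}}\,\mu,\qquad \Delta v_+\ge\chi_{\{v\ge0\}}\,\mu.
$$

*Proof.* For $\zeta\ge0$ and $H$ Lipschitz and nondecreasing, testing with $\zeta H(v)$ gives
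$$
\int H(v)\,\nabla v\cdot\nabla\zeta\le-\int\zeta H(v)\,d\mu.
$$
We let $H$ tend boundedly and pointwise to $\chi_{(0,\infty)}$ or to $\chi_{[0,\infty)}$. In both cases, the left-hand side tends to $\int\nabla v_+\cdot\nabla\zeta$. ∎

**Lemma A.2.** *Let $s$ be continuous in $\mathbb R^3$, with $\mathcal Ls\ge0$ and $0\le s\le C(1+|z|)$. If $s\to0$ uniformly as $z\to+\infty$, then $s=0$.*

*Proof.* The function $b=1+e^{-z/2}\big(\cosh\frac{x_1}2+\cosh\frac{x_2}2\big)$ solves $\mathcal Lb=0$. Given $\varepsilon>0$, we have $s\le\varepsilon b$ outside a compact set, and hence everywhere. We then let $\varepsilon\to0$. ∎

**Lemma A.3.** *If $q_1,q_2\ge0$ and $q_1+q_2<1$, there are $\kappa_1,\kappa_2\ge0$ with $q_i(\kappa)=q_i$.*

*Proof.* If $q_i=0$, we set $\kappa_i=0$. In the remaining variables $\kappa_i>0$, we consider
$$
\Phi(\kappa)=\sum_{q_i>0}q_i\log\kappa_i-\int_0^\infty\frac{e^{-s/2}-4m(s)}{s}\,ds.
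$$
Then $\kappa_i\,\partial_{\kappa_i}\Phi=q_i-q_i(\kappa)$.

Let $\kappa^*=\max_i\kappa_i$. The integrand is nonnegative. If $\kappa^*>1$, the integral is at least
$$
\int_{1/\kappa^*}^1e^{-s/2}\big(1-(\kappa^*s)^{-1/2}\big)\frac{ds}s\ge\log\kappa^*-C.
$$
Since $q_1+q_2<1$, it follows that $\Phi\to-\infty$ if some $\kappa_i$ tends to $0$ or to $\infty$. A maximum point of $\Phi$ gives the desired $\kappa$. ∎
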